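\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\te}{\otimes}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
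\DeclareMathOperator{\Ext}{Ext}

\title[Interpolation for arbitrary schemes]{Interpolation and Bridgeland stability for arbitrary zero-dimensional schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the higher-rank interpolation problem for every zero-dimensional scheme $Z\subset\PP^2$. The slopes of the vector bundles $E$ with $E\te\cI_Z$ acyclic are the rational numbers $\mu\geq -s-\frac32$, where $s$ is the center of the Bridgeland wall destabilizing $\cI_Z$. We bound the rank that is needed and prove a conjecture of Coskun and Huizenga, who treated monomial schemes and complete intersections. We then extend the solution to every smooth projective surface, for all discriminants above a bound depending only on the polarized surface. In that range, an object is Bridgeland semistable precisely when it is cohomologically orthogonal to a semistable bundle with the corresponding invariants.
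\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Deciding when a finite scheme imposes independent conditions on the sections of a vector bundle is a basic step in constructing divisors on Hilbert schemes of points. In this paper, we determine the possible slopes of such bundles for an arbitrary finite subscheme of the plane, and we prove a corresponding result on every surface. We work over $\mathbb C$.

\begin{definition}
A vector bundle $E$ on a smooth projective surface $X$ is \emph{orthogonal} to $F\in D^b(X)$ if $E\te F$ is acyclic. When $F=\cI_Z$ is the ideal sheaf of a zero-dimensional scheme, we say that $E$ \emph{satisfies interpolation} for $Z$.
\end{definition}

\begin{problem}[{\cite[Problem 1.2]{CH}}]\label{prob}
Given a zero-dimensional scheme $Z\subset\PP^2$, find the slopes of all bundles satisfying interpolation for $Z$.
\end{problem}

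Huizenga \cite{Hu} answered this question for general points. Coskun and Huizenga \cite{CH} answered it for monomial schemes and complete intersections, and obtained a sufficient condition for other schemes by degeneration. Leal, Lozano Huerta and Ryan \cite{LLR} treated further families, including the general members of certain extremal divisors in the Hilbert scheme. The analogous problem for a general stable sheaf is studied in \cite{CHW,CHK}.

Let $Z\subset \PP^2$ be nonempty. In the $(s,t)$-half-plane of Bridgeland stability conditions, $\cI_Z$ is semistable on and outside a semicircular wall, and becomes unstable on crossing it \cite{ABCH}. Let $(s(Z),0)$ be the center of this wall. It is a rational point, and we set
$$\mu(Z)=-s(Z)-\frac32.$$

\begin{example}
If $Z$ is monomial, then $\mu(Z)$ is the largest horizontal or vertical slope of its block diagram \cite[Theorem 1.6]{CH}. If $Z$ is cut out by curves of degrees $a\leq b$, then $\mu(Z)=b+\frac{a-3}2$ by \cite[\S5]{CH}.
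\end{example}

Our first theorem removes the monomial hypothesis from \cite[Theorem 1.4]{CH} and makes the rank effective.

\begin{theorem}\label{thm-plane}
Let $Z\subset\PP^2$ be any zero-dimensional scheme of length $n\geq1$. A rational number $\mu$ is the slope of a vector bundle satisfying interpolation for $Z$ if and only if $\mu\geq\mu(Z)$.

If $\mu=p/q\geq\mu(Z)$ with $q>0$, and $m>n^2$, then the general prioritary bundle of rank $mq$, slope $\mu$ and Euler characteristic $nmq$ satisfies interpolation for $Z$.
\end{theorem}

When semistable bundles with these invariants exist, they are dense among prioritary bundles, so the general one satisfies interpolation too. The theorem shows that the set of slopes is always a closed ray with rational endpoint, as expected in \cite[Remark 3.10]{CH}. It also shows that the $\Theta$-divisors of slope $\mu$ on the Hilbert scheme have common zero locus exactly $\{Z:\mu(Z)>\mu\}$. Li and Zhao \cite{LZ} matched the Bridgeland walls with the stable base locus walls; the new point is that divisors coming from vector bundles detect semistability at every point. We also obtain the conjecture stated in the introduction of \cite{CH}.

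\begin{corollary}\label{cor-conj}
Let $0\to A\to\cI_Z\to Q\to0$ be a destabilizing sequence along the wall of $Z$. Every bundle of minimal slope satisfying interpolation for $Z$ is orthogonal to both $A$ and $Q$.
\end{corollary}

To state the more general results, let $H$ be a very ample divisor on $X$ and let $K$ be the canonical divisor. A \emph{type} is a numerical class $\zeta=(1,D,\hf D^2-\Delta)$ with $D\in N^1(X)_\Q$ and $\Delta\in\Q$. A bundle $E$ has type $\zeta$ if $\ch E=\rk(E)\zeta$ numerically. Put
\begin{equation}\label{eq-Bt}
B=\hf K-D,\qquad \hf t^2H^2=\Delta+\tfrac18K^2-\chi(\OO_X).
\end{equation}
When $t>0$, let $\sigma_\zeta$ be the Bridgeland stability condition with parameters $(B,tH)$, recalled in \S\ref{sec-prelim}. On $\PP^2$, it is the point $(s,t)$ with $s=-\mu-\frac32$ and $t^2=2\Delta+\frac14$, as in \cite[Proposition 4.1]{CH}. Theorem \ref{thm-plane} comes from a formula for the cohomology of an arbitrary object.

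\begin{theorem}\label{thm-cohomology}
Let $\zeta$ be a type on $\PP^2$ with $\Delta>-\frac18$, and let $F\in D^b(\PP^2)$. Denote by $F^{(i)}$ the part of the $\sigma_\zeta$-Harder--Narasimhan filtration of $F$ with phases in $(\hf-i,\frac32-i)$. There is a bundle $E$ of type $\zeta$ such that
$$h^i(E\te F)=|\chi(E\te F^{(i)})|\qquad\text{for all }i.$$
If $\Delta\geq0$, the general prioritary bundle of type $\zeta$ and sufficiently large and divisible rank has this property.
\end{theorem}

The proof uses the Beilinson quiver, which has no substitute on most surfaces. Nevertheless, the link between interpolation and stability persists.

\begin{theorem}\label{thm-surface}
For every smooth projective surface $X$ and very ample divisor $H$, there is a constant $t_0>0$ with the following property. Let $\zeta$ be a type with $t\geq t_0$, and let $F$ be a nonzero object in the heart of $\sigma_\zeta$. Then $F$ is $\sigma_\zeta$-semistable of phase $\hf$ if and only if it is orthogonal to a slope semistable vector bundle of type $\zeta$.
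\end{theorem}

\begin{corollary}\label{cor-surface}
Let $Z\subset X$ be any zero-dimensional scheme of length $n$. Let $D$ be a $\Q$-divisor with
$$(D-\hf K)\cdot H>0\qquad\text{and}\qquad (D-\hf K)^2-2n=t^2H^2,\quad t\geq t_0.$$
There is a slope semistable bundle with $c_1/\rk\equiv D$ satisfying interpolation for $Z$ if and only if $\cI_Z$ is semistable for the stability condition with parameters $(\hf K-D,tH)$.
\end{corollary}

The constant $t_0$ is independent of $F$, $Z$ and $n$. Since semistable bundles have $\Delta\geq0$, only a bounded interval of discriminants is left undecided. Theorem \ref{thm-surface} is false without a lower bound on $t$ (Remark \ref{rem-Ulrich}). We do not determine the best $t_0$, and we give no rank bound outside the plane.

Theorem \ref{thm-surface} is an analogue of Faltings' cohomological criterion for semistability on curves \cite{Fa}. \'Alvarez-C\'onsul and King \cite{AK} gave a criterion of this kind for Gieseker stability, using maps between sums of very negative line bundles. Lahoz and Rojas \cite{LR} expressed cohomological rank functions on abelian surfaces through Harder--Narasimhan filtrations, in the spirit of Theorem \ref{thm-cohomology}. The recent papers \cite{Pr1,Pr2} prove ampleness of the Bayer--Macr\`i class on Bridgeland moduli spaces. Ampleness alone does not provide orthogonal bundles, and we do not use it.

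Our argument in the plane combines two known ideas: the quiver description of Bridgeland stability \cite{ABCH}, and the detection of semistable modules by determinants \cite{DW,DZ,SV,Fei}. On a general surface we first construct bundles whose unwanted cohomology is small compared with their rank. This step is modeled on the computation of generic homomorphisms of quiver representations by Schofield and Crawley-Boevey \cite{Sch,CB}, with extensions taking the place of deformations. Two further extensions then remove the error.

In \S\ref{sec-prelim}, we collect background on stability conditions and spaces of matrices. In \S\ref{sec-converse}, we show that orthogonality forces semistability. The plane is treated in \S\ref{sec-plane}. We construct approximately orthogonal bundles in \S\ref{sec-approx} and prove Theorem \ref{thm-surface} in \S\ref{sec-exact}.

\section{Preliminaries}\label{sec-prelim}

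In this section, we fix notation and record three elementary lemmas.

\subsection{Sheaves}
Tensor products are derived, $H^i$ denotes hypercohomology, and $\cH^i$ denotes a cohomology sheaf. We write $F(j)=F\te\OO_X(jH)$. The slope of a sheaf is $c_1\cdot H/(\rk\cdot H^2)$, and is $+\infty$ for torsion sheaves. Semistability of sheaves means slope semistability. The \emph{slopes} of a sheaf are those of its Harder--Narasimhan factors, the extreme ones being $\mu_{\min}$ and $\mu_{\max}$. Put $\kappa=K\cdot H/H^2$.

A torsion-free sheaf $E$ on $\PP^2$ is \emph{prioritary} if $\Ext^2(E,E(-1))=0$. By \cite{HiL} (see \cite[Theorem 3.5 and Remark 3.6]{CH}), the stack of prioritary sheaves of a given Chern character is irreducible. In rank at least $2$, its general member is a bundle with $\mu_{\max}-\mu_{\min}\leq1$.

We also use two results of \cite{CH}. Suppose $Z\subset\PP^2$ is nonempty and $E$ is a bundle with $H^1(E\te\cI_Z)=0$.
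\begin{enumerate}
\item[(CH1)] For each rational $\mu'\geq\mu(E)$, the general prioritary bundle of slope $\mu'$, of sufficiently large and divisible rank, and numerically orthogonal to $\cI_Z$, satisfies interpolation for $Z$ \cite[Theorem 3.8]{CH}.
\item[(CH2)] If $\mu(E)$ is minimal among bundles with this vanishing, then $E$ is semistable \cite[Theorem 3.3]{CH}.
\end{enumerate}

\subsection{Bridgeland stability}
Fix a type $\zeta$ with $t>0$, and put
$$\mu=D\cdot H/H^2,\qquad s=\hf\kappa-\mu,\qquad\theta(F)=\chi(\zeta\cdot\ch F).$$
For $\beta\in\mathbb R$, let $\cA_\beta$ be the heart of complexes $F$ in degrees $-1,0$ such that $\mu_{\min}(\cH^0F)>\beta$ and $\cH^{-1}F$ is torsion-free with $\mu_{\max}\leq\beta$. Let $d_\beta(F)=c_1(F)\cdot H-\beta\rk(F)H^2$. The stability condition $\sigma_\zeta$ has heart $\cA_s$, and by Riemann--Roch and \eqref{eq-Bt} its central charge is
$$-\int_Xe^{-B-itH}\ch F=-\theta(F)+it\,d_s(F).$$
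These stability conditions were constructed in \cite{Br,AB}. They vary continuously with the parameters and satisfy the support property: the norm of the numerical class of a semistable object is at most a constant times the modulus of its central charge. For rational $\beta$, the category $\cA_\beta$ is noetherian. See \cite[\S6]{MS} for these facts.

For $\beta=s+u$ with $|u|<t$, the stability condition with parameters $(B+uH,\sqrt{t^2-u^2}H)$ has central charge $-\theta+(u+i\sqrt{t^2-u^2})d_\beta$. After a real linear change of coordinates, we obtain a continuous family of stability conditions
$$\tau_\beta=(\cA_\beta,\,-\theta+id_\beta),\qquad s-t<\beta<s+t.$$
Denote their slicings by $\cP_\beta$. The function $\theta$ is positive on semistable objects with phase in $(\hf,\frac32)$, negative for phases in $(-\hf,\hf)$, and zero at half-integral phases. The next lemma is a form of the familiar constancy of stability along a potential wall.

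\begin{lemma}\label{lem-constant}
The categories $\cP_\beta(\leq\hf)$ and $\cP_\beta(\geq\hf)$ do not depend on $\beta\in(s-t,s+t)$.
\end{lemma}

\begin{proof}
Take $\beta,\beta'$ so close that the extreme phases of every object differ by less than $\frac14$. Let $F\in\cP_\beta(\leq\hf)$, and let $F'\to F\to F''$ be its decomposition into $\tau_{\beta'}$-phases $>\hf$ and $\leq\hf$. The $\tau_{\beta'}$-phases of $F'$ lie in $(\hf,\frac34)$, so $\theta(F')>0$ unless $F'=0$. Its $\tau_\beta$-phases exceed $\frac14$, and the triangle $F''[-1]\to F'\to F$ shows that they are at most $\hf$. Hence $\theta(F')\leq0$ and $F'=0$. The other assertion is dual.
\end{proof}

We therefore drop $\beta$ from the notation when phases are compared with half-integers, and write $F_{>1/2}$, $F_{\leq 1/2}$, and so on, for the truncations. The nonzero objects of $\cP(\hf)$ are the $\sigma_\zeta$-semistable objects of phase $\hf$. They lie in $\cA_\beta$ for every $\beta\in(s-t,s+t)$. Letting $\beta$ approach the ends of this interval gives, for a sheaf $N$,
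\begin{equation}\label{eq-sheaves}
\begin{aligned}
\mu_{\min}(N)>s-t&\ \Longrightarrow\ N\in\cP(>-\hf),\\
\mu_{\max}(N)<s+t&\ \Longrightarrow\ N\in\cP(<\hf).
\end{aligned}
\end{equation}

\subsection{Spaces of matrices}
The regularity lemma of Ivanyos, Qiao and Subrahmanyam \cite[Lemma 5.6]{IQS} (see also \cite[\S2]{DM}) states that, for a linear space $\cX$ of complex matrices, the maximal rank in $\cX\te\mathrm{Mat}_{m\times m}$ is divisible by $m$. Combined with the dimension count of \cite{CB}, it gives an effective form of the determinantal criterion of \cite{DW,DZ,SV,Fei}.

\begin{lemma}\label{lem-module}
Let $M$ be a module with dimension vector $(d_j)$ over a basic finite-dimensional algebra. Let $P,Q$ be finitely generated projective modules, and let $m>\frac14\sum d_j^2$. For a general $\varphi:Q^m\to P^m$, consider
$$\varphi^*:\Hom(P^m,M)\to\Hom(Q^m,M).$$
\begin{enumerate}
\item If $\hom(P,M')\leq\hom(Q,M')$ for all submodules $M'$, then $\varphi^*$ is injective.
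\item If $\hom(P,M'')\geq\hom(Q,M'')$ for all quotients $M''$, then $\varphi^*$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the pairs $(\varphi,v)$, where $v:P^m\to M$ and $v\varphi=0$. Stratify them by the dimension vector $(d_j')$ of the image $M'$ of $v$. The submodule $M'$ depends on at most $\sum d_j'(d_j-d_j')\leq\frac14\sum d_j^2$ parameters, and $v$ on at most $m\hom(P,M')$ more. As $Q$ is projective, $v\varphi=0$ imposes $m\hom(Q,M')$ independent conditions on $\varphi$. In case (1), the kernel of a general $\varphi^*$ thus has dimension at most $\frac14\sum d_j^2<m$. This dimension is divisible by $m$ by the regularity lemma, so it is zero. Part (2) is part (1) for the dual module over the opposite algebra.
\end{proof}

\begin{lemma}\label{lem-count}
Let $\cX\te V\to W$ be a linear map of finite-dimensional spaces. Suppose $\dim\cX f\geq k\dim V$ for every nonzero $f\in V$. For general $(e_i)\in\cX^k$, the map $V^k\to W$ given by $(f_i)\mapsto\sum e_if_i$ is injective.
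\end{lemma}

\begin{proof}
Killing a given point of $\PP(V^k)$ imposes at least $k\dim V>\dim\PP(V^k)$ conditions on $(e_i)$.
\end{proof}

\section{Orthogonality implies stability}\label{sec-converse}

Here we prove the easier direction of our theorems, on an arbitrary surface. Call a bundle \emph{adapted} to $\zeta$ if each of its slopes differs from $\mu$ by less than $t-\hf\kappa$. On $\PP^2$, this bound is $t+\frac32$.

\begin{lemma}\label{lem-easy}
Let $E$ be a vector bundle.
\begin{enumerate}
\item If $\mu_{\max}(E)<\mu+(t-\hf\kappa)$ and $F\in\cP(\leq\hf)$, then $H^i(E\te F)=0$ for $i\leq-1$.
\item If $\mu_{\min}(E)>\mu-(t-\hf\kappa)$ and $F\in\cP(\geq\hf)$, then $H^i(E\te F)=0$ for $i\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq-sheaves}, we have $E^*\in\cP(>-\hf)$ in the first case and $E^*(K)\in\cP(<\hf)$ in the second. The group $H^i(E\te F)$ equals $\Hom(E^*,F[i])$ and is dual to $\Hom(F,E^*(K)[2-i])$. Now compare phases.
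\end{proof}

\begin{proposition}\label{prop-converse}
Let $E$ be an adapted bundle of type $\zeta$, and let $F\in D^b(X)$.
\begin{enumerate}
\item If $H^i(E\te F)=0$ for $i\leq0$, then $E$ is orthogonal to $F_{>1/2}$. If $H^i(E\te F)=0$ for $i\geq1$, then $E$ is orthogonal to $F_{<1/2}$.
\item If $F\in\cA_s$ and $E$ is orthogonal to $F$, then $F\in\cP(\hf)$. Moreover, $E$ is orthogonal to every subobject and quotient of $F$ in $\cP(\hf)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove the first half of (1) by induction on the largest phase of $F$; the second half is dual. There is nothing to prove if $F\in\cP(\leq\hf)$. Otherwise, the inductive hypothesis for $F[-1]$ shows that $E$ is orthogonal to $F_{>3/2}$. Since $\theta\geq0$ for phases in $(\hf,\frac32]$, we get $\chi(E\te F_{>1/2})\geq0$. Lemma \ref{lem-easy} and the exact sequence
$$H^{i-1}(E\te F_{\leq1/2})\to H^i(E\te F_{>1/2})\to H^i(E\te F)$$
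show that $E\te F_{>1/2}$ has cohomology only in degree $1$. It is therefore acyclic.

In (2), part (1) gives $\theta(F_{>1/2})=\theta(F_{<1/2})=0$. The phases of these objects lie in $(\hf,1]$ and $(0,\hf)$, so both vanish. If $A\subset F$ in $\cP(\hf)$, then $H^0(E\te A)$ injects into $H^0(E\te F)=0$ by Lemma \ref{lem-easy}. The only remaining group is $H^1(E\te A)$, which vanishes since $\theta(A)=0$. The quotient is then orthogonal to $E$ as well.
\end{proof}

\section{Interpolation in the plane}\label{sec-plane}

In this section, $X=\PP^2$ and $H$ is a line. We prove Theorems \ref{thm-plane} and \ref{thm-cohomology} by constructing $E$ from a resolution of Gaeta type.

\subsection{The bundles}\label{ss-bundles}
Choose $q>0$ such that $q\zeta$ is the Chern character of a class in $K(\PP^2)$. Let $a=\lfloor s+t\rfloor+1$, and write
$$\zeta=n_0\ch\OO(-a)+n_1\ch\OO(-a-1)+n_2\ch\OO(-a-2).$$
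Let $P_0$ be the sum of the bundles $\OO(-a-j)^{qn_j}$ with $n_j>0$. Let $P_1$ be the sum of the bundles $\OO(-a-j)^{-qn_j}$ with $n_j<0$. Since $\theta(\OO(y))=\hf((y-s)^2-t^2)$, we have $n_0=\theta(\OO(a))>0$ and $n_2=\theta(\OO(a-1))$. For $mq\geq2$, let $E_m$ be the cokernel of a general map:
\begin{equation}\label{eq-Gaeta}
0\to P_1^m\to P_0^m\to E_m\to0.
\end{equation}

\begin{lemma}\label{lem-Gaeta}
The sequence \eqref{eq-Gaeta} is exact, and $E_m$ is an adapted bundle of type $\zeta$. If $n_2\leq0$, which holds whenever $\Delta\geq0$, then $E_m$ is a general prioritary bundle. If $n_2>0$, then $P_1=0$ and all three $n_j$ are positive.
\end{lemma}

\begin{proof}
Suppose $n_2>0$. Then $a-1<s-t$, so $a-1<s<a$ and $n_0+n_2<\hf$. Hence $n_1=1-n_0-n_2>0$. The slopes of $P_0$ differ from $\mu=-s-\frac32$ by less than $\frac32$, so $E_m$ is adapted. Also $2t<1$, that is, $\Delta<0$.

Suppose $n_2\leq0$. Then $P_1^*\te P_0$ is globally generated, so a general map is injective on every fiber when $mq\geq2$. The vanishing of $\Ext^1(P_1,P_0(-1))$ and $\Ext^2(P_0,P_0(-1))$ gives $\Ext^2(E_m,P_0(-1))=0$, so $E_m$ is prioritary. The Kodaira--Spencer map
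$$\Hom(P_1^m,P_0^m)\to\Hom(P_1^m,E_m)\to\Ext^1(E_m,E_m)$$
is onto, because $\Ext^1(P_1,P_1)=\Ext^1(P_0,E_m)=0$. Thus $E_m$ is a general prioritary bundle, and its slopes differ from $\mu$ by at most $1$.
\end{proof}

By Beilinson's theorem \cite{Be}, the objects $M$ such that $M(-a-j)$ has cohomology only in degree $1$, for $j=0,1,2$, form the heart $\cB$ of a bounded $t$-structure. The functor $M\mapsto\bigoplus_jH^1(M(-a-j))$ identifies $\cB$ with the finite-dimensional modules over the endomorphism algebra of $\bigoplus_j\OO(a+j)$. The bundles $P_i^*$ determine projective modules, which represent the functors $H^1(P_i\te-)$. For $M\in\cB$, the only cohomology of $E_m\te M$ appears in the sequence
$$0\to H^0(E_m\te M)\to H^1(P_1\te M)^m\to H^1(P_0\te M)^m\to H^1(E_m\te M)\to0.$$
In particular, $q\theta(M)=h^1(P_1\te M)-h^1(P_0\te M)$. Lemma \ref{lem-module} now reads as follows.

\begin{lemma}\label{lem-heart}
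Let $M\in\cB$ and $m>\frac14\sum_{j=0}^2h^1(M(-a-j))^2$. If $\theta\leq0$ on all subobjects of $M$ in $\cB$, then $H^0(E_m\te M)=0$. If $\theta\geq0$ on all its quotients, then $H^1(E_m\te M)=0$.\qed
\end{lemma}

\subsection{Cohomology of an arbitrary object}

\begin{proposition}\label{prop-vanishing}
Let $F\in D^b(\PP^2)$ and $m\gg0$. If $F\in\cP(\leq\hf)$, then $H^i(E_m\te F)=0$ for $i\leq0$. If $F\in\cP(\geq\hf)$, then $H^i(E_m\te F)=0$ for $i\geq1$.
\end{proposition}

\begin{proof}
Write $E=E_m$. Let $M$ be the zeroth cohomology object of $F$ with respect to $\cB$, and choose $M'\subset M$ maximizing $\theta$. Then $\theta\geq0$ on the quotients of $M'$, and $\theta\leq0$ on the subobjects of $M/M'$. Form the triangle $F'\to F\to F''$ in which $F'$ is built from $M'$ and the cohomology objects of negative degree, and $F''$ from $M/M'$ and those of positive degree. By Lemma \ref{lem-heart},
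$$H^i(E\te F')=0\quad(i\geq1),\qquad H^i(E\te F'')=0\quad(i\leq0).$$

Suppose $F\in\cP(\leq\hf)$. Objects of $\cP(>\hf)$ admit no nonzero maps to $F$ or $F[-1]$, so $F'_{>1/2}\cong(F''[-1])_{>1/2}$. Proposition \ref{prop-converse}(1), applied to $F''[-1]$ and to $F'$, shows that $E$ is orthogonal to $F'_{>1/2}$ and $F'_{<1/2}$. Thus $E\te F'$ has the same cohomology as the tensor product of $E$ with an object of $\cP(\hf)$. It has Euler characteristic zero, and no cohomology in negative degrees by Lemma \ref{lem-easy}. It has none in positive degrees either, so it is acyclic. Hence $H^i(E\te F)=H^i(E\te F'')=0$ for $i\leq0$.

If $F\in\cP(\geq\hf)$, then $F''_{<1/2}\cong(F'[1])_{<1/2}$, and the same argument shows that $E\te F''$ is acyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cohomology}]
Apply Proposition \ref{prop-vanishing} to shifts of the finitely many Harder--Narasimhan factors of $F$. A factor with phase in $(\hf-i,\frac32-i)$ has $E_m$-twisted cohomology only in degree $i$, and a factor of half-integral phase has none. The factors are ordered by decreasing phase, so all connecting maps vanish. The formula follows, and the last assertion follows from Lemma \ref{lem-Gaeta}.
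\end{proof}

\subsection{Ideal sheaves}

\begin{proof}[Proof of Theorem \ref{thm-plane}]
Let $\zeta$ be the type of slope $\mu$ with $\theta(\cI_Z)=0$. Then $t^2=s^2-2n$. When $s<0$ and $t>0$, the point $\sigma_\zeta$ is therefore the top of the potential wall for $\cI_Z$ centered at $s=-\mu-\frac32$.

Suppose $\mu=p/q\geq\mu(Z)$, so that $\cI_Z\in\cP(\hf)$. The class $q\zeta$ is integral, as its rank, degree and Euler characteristic are $q$, $p$ and $nq$. By Proposition \ref{prop-vanishing}, $E=E_m$ satisfies interpolation for $m\gg0$. We must have $n_2\leq0$, since otherwise the quadratic polynomial $\chi(\cI_Z(y))$ would have three roots.

To bound $m$, note that $n_0>0$ gives an inclusion $\cI_Z(-a)\subset E\te\cI_Z$. Hence $H^0(\cI_Z(-a-j))=0$ for $j\geq0$. Since $s+t<0$, we have $a\leq0$, so $H^2(\cI_Z(-a-j))=0$ for $j\leq2$. Thus $\cI_Z\in\cB$, and each entry of its dimension vector is at most $n$. A subobject $M'\subset\cI_Z$ in $\cB$ has $H^0(E\te M')\subset H^0(E\te\cI_Z)=0$, so $\theta(M')\leq0$. Lemma \ref{lem-heart} gives $H^0(E_m\te\cI_Z)=0$ for every $m>n^2$. As $\theta(\cI_Z)=0$, the general prioritary bundle $E_m$ satisfies interpolation.

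Conversely, suppose a bundle of slope less than $\mu(Z)$ satisfies interpolation. Choose a rational $\mu$ just below $\mu(Z)$, so that $\cI_Z$ is $\sigma_\zeta$-unstable. By (CH1), a general prioritary bundle of type $\zeta$ and suitable rank satisfies interpolation. This bundle is adapted, contradicting Proposition \ref{prop-converse}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-conj}]
By Theorem \ref{thm-plane} and (CH1), $\mu(Z)$ is also the least slope of a bundle with $H^1(E\te\cI_Z)=0$. By (CH2), an interpolating bundle of this slope is semistable, hence adapted. The destabilizing sequence is exact in $\cP(\hf)$, so Proposition \ref{prop-converse}(2) applies.
\end{proof}

\section{Approximate orthogonality}\label{sec-approx}

We return to an arbitrary surface. The goal of this section is Proposition \ref{prop-controlled}, which bounds $h^0(E\te F)/\rk E$ for suitable $E$ by the values of $\theta$ on subobjects of $F$.

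\subsection{Admissible classes}
Choose divisors $D_1,\dots,D_p$ forming a basis of $N^1(X)_\Q$, and an integer $\rho\geq1$ such that $\OO_X$ is $\rho$-regular. Set
$$C_0=1+\sum_i|D_i\cdot H|/H^2,\qquad C=C_0+\rho+|\kappa|+4.$$

\begin{definition}
A class $\cE$ of nonzero bundles of type $\zeta$ is \emph{admissible} if it has the following properties.
\begin{enumerate}
\item[(A1)] It is closed under extensions.
\item[(A2)] All slopes of its members lie in $[\mu-C_0,\mu+C_0]$. For each $F\in D^b(X)$, the ratio $h^0(E\te F)/\rk E$ is bounded on $\cE$.
\item[(A3)] Given a sheaf $N$ with $\mu_{\min}(N)>-\mu-C$ and a bundle $N'$ with $\mu_{\max}(N')<-\mu+C$, some $E\in\cE$ has $H^2(E\te N)=H^0(E\te N')=0$.
\end{enumerate}
\end{definition}

The members satisfying given vanishing conditions as in (A3) again form an admissible class, as one sees by taking direct sums of the test sheaves.

\begin{lemma}\label{lem-seed}
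There is a constant $\Delta_0=\Delta_0(X,H)$ such that every type with $\Delta>\Delta_0$ has an admissible class.
\end{lemma}

\begin{proof}
Write $D=\sum x_iD_i$. Let $V$ be the tensor product over $i$ of sums of copies of $\OO(\lfloor x_i\rfloor D_i)$ and $\OO((\lfloor x_i\rfloor+1)D_i)$, in proportions chosen so that $c_1(V)/\rk V=D$. Its slopes are within $C_0-1$ of $\mu$, and its discriminant $\Delta_V$ is bounded independently of $D$.

Fix a finite map $\pi:X\to\PP^2$ with $\pi^*\OO(1)=\OO(H)$. Pullback by $\pi$ preserves slopes and semistability \cite[Lemma 3.2.2]{HL}. Let $\zeta_0$ be the type on $\PP^2$ of slope $0$ and discriminant $(\Delta-\Delta_V)/H^2$. Consider the bundles $V\te\pi^*E_m$, where $E_m$ has type $\zeta_0$, a resolution \eqref{eq-Gaeta}, and slopes in $[-1,1]$. They have type $\zeta$. Let $\cE$ be their closure under extensions. Then (A1) holds, and (A2) follows from the resolution.

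For (A3), the projection formula reduces us to the cohomology of $E_m$ tensored with $\pi_*(V\te N)$ and $\pi_*(V\te N')$. A semistable subsheaf $U$ of the latter gives a nonzero map $\pi^*U\to V\te N'$. By duality for $\pi$, a semistable torsion-free quotient $U$ of the former gives a nonzero map $V\te N\to\pi^*U^{**}\te\OO(K+3H)$. Therefore
$$\mu_{\min}(\pi_*(V\te N))>-C-C_0-\kappa-3,\qquad\mu_{\max}(\pi_*(V\te N'))<C+C_0.$$
When $\Delta$ exceeds a constant, \eqref{eq-sheaves} for $\zeta_0$ puts these sheaves in $\cP(>-\hf)$ and $\cP(<\hf)$, respectively. Proposition \ref{prop-vanishing}, applied to $\pi_*(V\te N)[1]$ and $\pi_*(V\te N')$, gives the required vanishing for $m\gg0$.
\end{proof}

\subsection{Decreasing the number of sections}
Fix a rational number $\beta$ with
\begin{equation}\label{eq-beta}
-\mu-C\leq\beta<-\mu-C_0.
\end{equation}
Subobjects and quotients are taken in $\cA_\beta$. If $E$ belongs to an admissible class, then $E^*\in\cA_\beta$. For $F\in\cA_\beta$, it follows that $E\te F$ has cohomology only in degrees $0,1,2$. Since $H^2(E\te F)=H^2(E\te\cH^0F)$, the condition $H^2(E\te F)=0$ cuts out an admissible subclass. Put
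$$\cE(F,x)=\{E\in\cE:h^0(E\te F)\leq x\rk E\}.$$
This class always satisfies (A1) and (A2). Call $F\in\cA_\beta$ \emph{controlled} if $\cE(F,x)$ is admissible for every admissible $\cE$ and every $x>\sup_{A\subset F}\theta(A)$. The supremum includes $A=0$.

\begin{lemma}\label{lem-rank}
Let $\cE$ be admissible and let $P,F\in\cA_\beta$. Suppose that, for every nonzero $A\subset F$, the quotient $F/A$ is controlled and $\theta(A)\leq b$. Suppose also that $h^0(E\te F)\geq h\rk E$ for all $E\in\cE$, and let $\gamma<h-b$. Then there is an $E\in\cE$ such that, for every nonzero $f:P\to F$, the map
$$f_*:H^1(E\te P)\to H^1(E\te F)$$
has rank at least $\gamma\rk E$. One $E$ can be chosen for finitely many data $(P,F,b,h,\gamma)$ simultaneously.
\end{lemma}

\begin{proof}
We may assume $\gamma>0$. Choose $\gamma<\gamma_1<h-b$. First fix $f\neq0$, with kernel $N$, image $A$ and cokernel $Q$. Every subobject of $Q$ has $\theta\leq b-\theta(A)$. Since $Q$ is controlled, the conditions
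$$H^2(E\te N)=H^2(E\te A)=0,\qquad h^0(E\te Q)\leq(h-\gamma_1-\theta(A))\rk E$$
define an admissible subclass. For its members, $H^1(E\te P)\to H^1(E\te A)$ is onto. The long exact sequence of $0\to A\to F\to Q\to0$ then gives
$$\rk f_*=h^0(E\te F)-\chi(E\te A)-h^0(E\te Q)\geq\gamma_1\rk E.$$
Passing to subclasses repeatedly, we can arrange this for any finite set of maps $f$.

Let $\Pi$ be the projective space of $\Hom(P,F)$. Let $\Sigma(E)\subset\Pi$ be the closed set where $\rk f_*<\gamma_1\rk E$. We have shown that $\Sigma(E)$ can be made to avoid any finite set. Choose $E_1,\dots,E_r$ successively so that $\Sigma(E_i)$ contains no irreducible component of $\Pi$ or of any intersection of earlier sets $\Sigma(E_j)$. Then each point lies in at most $\dim\Pi$ of these sets. Replace the $E_i$ by direct powers of equal rank, and let $E$ be their sum. For every $f\neq 0$,
$$\rk f_*\geq\gamma_1\Big(1-\frac{\dim\Pi}r\Big)\rk E,$$
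which suffices for large $r$. For several data, take $\Pi$ to be the disjoint union of the projective spaces.
\end{proof}

\begin{proposition}\label{prop-controlled}
Every object of $\cA_\beta$ is controlled.
\end{proposition}

\begin{proof}
Since $\cA_\beta$ is noetherian, we may assume that $F/A$ is controlled for every nonzero $A\subset F$. Let $\cE$ be admissible, and set
$$b=\sup_{A\subset F}\theta(A)\geq0,\qquad h=\inf\{x:\cE(F,x)\text{ is admissible}\}.$$
The number $h$ is finite by (A2). Suppose $h>b$. Fix a rational $\gamma\in(0,h-b)$, and let $0<\eta<h-b-\gamma$.

The class $\cE(F,h-\eta)$ fails (A3) for some pair $(N,N')$. Let $\cE'$ consist of the members of $\cE(F,h+\eta)$ satisfying the vanishing for this pair. It is admissible, and all its members satisfy
\begin{equation}\label{eq-pinch}
(h-\eta)\rk E\leq h^0(E\te F)\leq(h+\eta)\rk E.
\end{equation}
Fix $E\in\cE'$ of rank $r$, and put $V=H^0(E\te F)=\Hom(E^*,F)\neq0$. Lemma \ref{lem-rank} gives $E'\in\cE'$, of rank $r'$, such that every nonzero $f\in V$ induces a map
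$$\Ext^1(E,E')=H^1(E'\te E^*)\to H^1(E'\te F)$$
of rank at least $\gamma r'$. Replacing $E'$ by a direct power, we may assume that $k=\gamma r'/\dim V$ is an integer. Take a general extension
$$0\to E'\to E''\to E^k\to0.$$
By Lemma \ref{lem-count}, the connecting map $V^k\to H^1(E'\te F)$ is injective. Hence $h^0(E''\te F)=h^0(E'\te F)$. But $E''\in\cE'$ has rank $r'+kr$, and $kr\geq\gamma r'/(h+\eta)$. Now \eqref{eq-pinch} yields
$$(h-\eta)\Big(1+\frac\gamma{h+\eta}\Big)\leq h+\eta,$$
which is false for small $\eta$.
\end{proof}

\section{Interpolation on an arbitrary surface}\label{sec-exact}

We now pass from approximate to exact orthogonality. For a semistable object $F$, we first find bundles $T_+$ and $T_-$ whose tensor products with $F$ have cohomology only in degree $0$ and only in degree $1$, respectively. A relatively small number of copies of these bundles will absorb the error left by Proposition \ref{prop-controlled}.

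\subsection{Regularity}
Call $G\in D^b(X)$ \emph{regular} if $\cH^iG=0$ for $i>0$ and $H^1(G(-1))=H^2(G(-2))=0$. The groups $H^i(G(j))$ with $i\geq3$ then vanish automatically. Three sections of $\OO(H)$ without common zeros give the Koszul complex
\begin{equation}\label{eq-Koszul}
0\to\OO(-3)\to\OO(-2)^3\to\OO(-1)^3\to\OO\to0.
\end{equation}
As for sheaves, tensoring with it shows that a regular $G$ has $H^i(G(j))=0$ for $i\geq1$ and $j\geq-i$, and that $H^0(G)\te H^0(\OO(j))\to H^0(G(j))$ is onto for $j\geq0$. Taking $j\gg0$, we see that $H^0(G)$ generates $\cH^0G$.

\begin{lemma}\label{lem-product}
Let $T,E$ be bundles such that $T\te F$ is regular and $H^2(E\te T^*(-\rho))=0$. Then the product
$$\Ext^1(T,E)\te H^0(T\te F)\to H^1(E\te F)$$
is surjective. Consequently, for every $k\geq h^1(E\te F)$, there is an extension $0\to E\to\widetilde E\to T^k\to0$ with $H^1(\widetilde E\te F)=0$.
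\end{lemma}

\begin{proof}
Put $G=T\te F$, and form the triangle $N\to H^0(G)\te\OO\to G$. The properties above and the $\rho$-regularity of $\OO$ show that $N(\rho)$ is regular. Thus $\cH^0N$ is a quotient of a sum of copies of $\OO(-\rho)$, and $H^2(E\te T^*\te N)=0$. It follows that $H^1(E\te T^*)\te H^0(G)$ surjects onto $H^1(E\te T^*\te T\te F)$. The trace $T^*\te T\to\OO$ splits, so the product is onto.

Choose $k$ pairs $(e_i,f_i)$ whose products span $H^1(E\te F)$. The extension with class $(e_i)$ has surjective connecting map, and $H^1(T\te F)=0$.
\end{proof}

\begin{lemma}\label{lem-T}
Let $\nu\in\Q$, and let $F\in D^b(X)$ have $\cH^iF=0$ for $i>0$. Assume the following.
\begin{enumerate}
\item[(a)] $H^2(T\te F)=0$ for every bundle $T$ with $\mu_{\min}(T)\geq\nu-C_0-1$.
\item[(b)] For every $\epsilon>0$ and every bundle $N$ with $\mu_{\min}(N)\geq-\nu-3-\rho$, there is a bundle $E$ of slope $\nu$ with $\mu_{\min}(E)\geq\nu-C_0$, $H^2(E\te N)=0$ and $h^1(E\te F)\leq\epsilon\rk E$.
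\end{enumerate}
Then there is a nonzero bundle $T$, with slopes in $[\nu-C_0,\nu+2]$, such that $T\te F$ is regular.
\end{lemma}

\begin{proof}
By descending induction on $j\geq0$, we construct a nonzero bundle $T_j$ with slopes in $[\nu+j-C_0,\nu+j+1]$ and $H^1(T_j\te F)=0$. By (a), $T_j(1)\te F$ is then regular, so $T=T_0(1)$ proves the lemma.

It suffices to find a bundle $\widetilde E$ with
$$\mu_{\min}(\widetilde E)\geq\nu+j-C_0,\qquad\mu(\widetilde E)\leq\nu+j+1,\qquad H^1(\widetilde E\te F)=0.$$
Indeed, following the proof of \cite[Theorem 3.3]{CH}, let $U\subsetneq\widetilde E$ be the Harder--Narasimhan piece with slopes greater than $\nu+j+1$. It is saturated, hence locally free, so (a) gives $H^1((\widetilde E/U)\te F)=0$. The double dual of $\widetilde E/U$ differs from it by a sheaf of finite length, whose tensor product with $F$ has no cohomology in positive degrees. This double dual serves as $T_j$.

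For $j\gg0$, take $\widetilde E=E(j)$ with any $E$ from (b), and use Serre vanishing. Given $T_{j+1}$, put $T=T_{j+1}(1)$ and apply (b) to $N=T^*(j-\rho)$. By \eqref{eq-Koszul} and (a),
$$k:=h^1(E(j)\te F)\leq3^jh^1(E\te F)\leq3^j\epsilon\rk E.$$
Lemma \ref{lem-product} gives an extension $0\to E(j)\to\widetilde E\to T^k\to0$ with $H^1(\widetilde E\te F)=0$. For small $\epsilon$, its slope is at most $\nu+j+1$.
\end{proof}

\subsection{Construction of an orthogonal bundle}
Choose $t_0>C+|\kappa|$ so large that $t\geq t_0$ implies $\Delta>\Delta_0$. From now on assume $t\geq t_0$. Every bundle whose slopes are within $C$ of $\mu$ is then adapted to $\zeta$.

\begin{proposition}\label{prop-exact}
Every $F\in\cP(\hf)$ is orthogonal to a vector bundle of type $\zeta$.
\end{proposition}

\begin{proof}
Passing to Jordan--H\"older factors, we may assume that $F=\bigoplus F_j$ with each $F_j$ stable. Set $\beta=-\mu-C+1$. It lies in $(s-t,s+t)$, and it satisfies \eqref{eq-beta} for every type whose slope differs from $\mu$ by less than $1$.

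\emph{Step 1: the bundles $T_\pm$.} Subobjects of $F$ in $\cA_\beta$ have $\theta\leq0$. By Lemma \ref{lem-seed} and Proposition \ref{prop-controlled}, for each $\epsilon>0$ there is an admissible class on which $h^0(E\te F)\leq\epsilon\rk E$. On this class $h^1(E\te F)=h^0(E\te F)$, by Lemma \ref{lem-easy} and $\theta(F)=0$. Hence Lemma \ref{lem-T} applies to $F$ with $\nu=\mu$; its hypothesis (a) follows from Lemma \ref{lem-easy}. We obtain a bundle $T_+$ with slopes in $[\mu-C_0,\mu+2]$ such that $T_+\te F$ is regular.

Write $E^\dagger=E^*(K)$ and $G=R\mathcal Hom(F,\OO_X)[1]$. Serre duality reads
$$H^i(E\te F)^*=H^{1-i}(E^\dagger\te G).$$
Skyscraper sheaves have phase $1$, so for $i\geq1$ and $x\in X$ we have $\Hom(G[i],\OO_x)=\Hom(\OO_x,F[1-i])=0$. Thus $\cH^iG=0$ for $i>0$. Lemma \ref{lem-T} applies to $G$ with $\nu=\kappa-\mu$: hypothesis (a) is dual to Lemma \ref{lem-easy}(1), and (b) holds for the bundles $E^\dagger$ by the $H^0$ part of (A3). We obtain a bundle $S$ with slopes in $[\kappa-\mu-C_0,\kappa-\mu+2]$ such that $S\te G$ is regular. Put $T_-=S^\dagger$.

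Both $T_\pm$ are adapted. Therefore $T_+\te F_j$ has cohomology only in degree $0$, and $T_-\te F_j$ only in degree $1$. Put
$$V_j=H^0(T_+\te F_j),\qquad v_j=\dim V_j,\qquad w_j=h^1(T_-\te F_j).$$
We claim $v_j>0$. Otherwise, regularity and Lemma \ref{lem-easy} make $T_+(i)\te F_j$ acyclic for $i=0,1,2$. Then $\rk F_j=c_1(F_j)\cdot H=0$, contradicting $d_\beta(F_j)>0$.

Set $N=T_+^*(-\rho)$. By the choice of $C$, the bundles $T_+^*$, $N$ and $S$ lie in $\cA_\beta$. Moreover, $S\in\cP(<\hf)$ by \eqref{eq-sheaves}.

\emph{Step 2: perturbing the type.} Let $A$ be a nonzero subobject of $S$, or a nonzero proper subobject of some $F_j$, in $\cA_\beta$. Its $\tau_\beta$-phases lie in $(0,\hf]$. They are not all $\hf$, because $S\in\cP(<\hf)$ and $F_j$ is stable. Thus $\theta(A)<0$. The values of $\theta$ form a discrete group, so $\theta(A)\leq-4\gamma$ for some constant $\gamma>0$.

The support property, applied to the Harder--Narasimhan factors, bounds $\|\ch A\|$ by a constant times $|\theta(A)|+d_\beta(A)$. Since $d_\beta(A)\leq d_\beta(F\oplus S)$, the norm is bounded by a constant times $|\theta(A)|$. Hence, for every type $\zeta'$ sufficiently near $\zeta$, the function $\theta'=\chi(\zeta'\cdot\ch(-))$ satisfies
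\begin{equation}\label{eq-gap}
\theta'(A)\leq-2\gamma\qquad\text{for all such }A.
\end{equation}
For small positive rational numbers $\lambda$ and $\delta$, take
$$\zeta'=\zeta-\lambda\big(\ch T_+-\rk(T_+)\zeta\big)-\delta\big(\ch T_--\rk(T_-)\zeta\big).$$
Choose $\lambda$ so that $\lambda v_j\leq2\gamma$ for all $j$ and so that, for all $\delta\leq\lambda$, the type $\zeta'$ satisfies \eqref{eq-gap}, $|\mu'-\mu|<1$ and $\Delta'>\Delta_0$. Then choose $\delta$ with
\begin{equation}\label{eq-delta}
\delta\big(w_j+1+h^2(T_-\te T_+^*)\big)\leq\lambda\quad\text{for all }j,\qquad\delta\hom(N,S)\leq\gamma.
\end{equation}
We have $-2\gamma\leq\theta'(F_j)=-\lambda v_j+\delta w_j<0$. Thus $\theta'(A)\leq\theta'(F_j)<0$ for every nonzero $A\subset F_j$.

Now apply \S\ref{sec-approx} to $\zeta'$. Proposition \ref{prop-controlled} and (A3) give an admissible class satisfying (i) and (ii) below. Lemma \ref{lem-rank}, with $h=0$, gives a member $E'$ that also satisfies (iii) and (iv). Here $R=\rk E'$.
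\begin{enumerate}
\item[(i)] $h^0(E'\te F)\leq\delta R$.
\item[(ii)] $H^2(E'\te N)=0$ and $H^0(E'\te S(\rho))=0$.
\item[(iii)] Each nonzero $f\in V_j$ induces a map $H^1(E'\te T_+^*)\to H^1(E'\te F_j)$ of rank at least $(\lambda v_j-\delta w_j-\delta)R$.
\item[(iv)] Each nonzero $g:N\to S$ induces a map $H^1(E'\te N)\to H^1(E'\te S)$ of rank at least $\gamma R$.
\end{enumerate}
Replacing $E'$ by a direct power, we may assume that $k=\delta R$ and $l=\lambda R$ are integers.

\emph{Step 3: removing the sections.} Take a general extension
$$0\to T_-^k\to E_-\to E'\to0.$$
We claim that
\begin{equation}\label{eq-Eminus}
H^0(E_-\te F)=0\qquad\text{and}\qquad H^2(E_-\te N)=0.
\end{equation}
Both are open conditions, so we may verify them separately. By (i), (ii) and Serre duality, Lemma \ref{lem-product} applies to $S$, $E'^\dagger$ and $G$. It gives an extension $0\to E'^\dagger\to\widetilde E\to S^k\to0$ with $H^1(\widetilde E\te G)=0$. Then $E_-=\widetilde E^\dagger$ has the first property.

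For the second, by (ii) it suffices that the connecting map $H^1(E'\te N)\to H^2(T_-\te N)^k$ be onto. Serre duality gives
$$\Ext^1(E',T_-)=H^1(E'\te S)^*,\qquad H^2(T_-\te N)^*=\Hom(N,S).$$
For an extension class $(e_i)$, the transpose of the connecting map is, up to sign, $(g_i)\mapsto\sum e_i\circ g_{i*}$. It is injective for general $(e_i)$ by (iv) and Lemma \ref{lem-count}, because $\gamma R\geq k\hom(N,S)$. This proves \eqref{eq-Eminus}.

The bundle $E_-$ is adapted to $\zeta$. Hence the only cohomology of $E_-\te F_j$ is $W_j=H^1(E_-\te F_j)$, and
$$\dim W_j=-R\theta'(F_j)+kw_j=lv_j.$$

\emph{Step 4: the final extension.} Put $\cX=\Ext^1(T_+,E_-)$, and consider the products $\cX\te V_j\to W_j$. By \eqref{eq-Eminus} and Lemma \ref{lem-product}, $\cX V_j=W_j$. The cokernel of $\cX\to H^1(E'\te T_+^*)$ has dimension at most $k\,h^2(T_-\te T_+^*)$. So (iii) and \eqref{eq-delta} give, for every nonzero $f\in V_j$,
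$$\dim\cX f\geq\big(\lambda v_j-\delta w_j-\delta-\delta h^2(T_-\te T_+^*)\big)R\geq l(v_j-1).$$
Together, these statements show that $\dim\cX U\geq l\dim U$ for every subspace $U\subset V_j$.

Regard $(V_j,W_j)$ as a module over the Kronecker algebra with space of arrows $\cX$. Apply Lemma \ref{lem-module}(1), with $P$ the sum of $l$ copies of the projective at the source and $Q$ the projective at the sink. For $m\gg0$, a general extension
$$0\to E_-^m\to E\to T_+^{lm}\to0$$
has injective connecting maps $V_j^{lm}\to W_j^m$ for all $j$. The two sides have equal dimension, so $E\te F$ is acyclic. Finally,
$$\ch E=mR\big(\zeta'+\lambda\ch T_++\delta\ch T_-\big)$$
is a multiple of $\zeta$.
\end{proof}

\subsection{Semistability of the bundle}
It remains to make $E$ semistable, which we do by adding a summand to $F$.

\begin{proof}[Proof of Theorem \ref{thm-surface}]
A semistable bundle of type $\zeta$ is adapted, so one direction is Proposition \ref{prop-converse}(2).

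For the other, take a smooth curve $Y\in|3H|$. Its genus is positive, since $K+3H$ is the ramification class of $\pi$ and so is effective. Thus $Y$ carries semistable bundles of every rational slope. Choose one, $V$, with $\theta(V)=0$ as a sheaf on $X$. We claim that $V\in\cP(\hf)$.

By Lemma \ref{lem-constant}, the triangle $A=V_{>1/2}\to V\to V_{\leq1/2}$ is a short exact sequence in $\cA_\beta$ for every $\beta\in(s-t,s+t)$. Hence $A$ is a sheaf with $\mu_{\min}(A)\geq s+t$, and $M=\ker(A\to V)=\cH^{-1}(V_{\leq1/2})$ is torsion-free with $\mu_{\max}(M)\leq s-t$. If $M\neq0$, multiplication by the equation of $Y$ gives a nonzero map $A(-3)\to M$. This forces $2t\leq3$, which is false. So $A$ is a subsheaf of $V$, and $\theta(A)\leq0$ by semistability of $V$. Since the phases of $A$ lie in $(\hf,1]$, we get $A=0$. As $\theta(V)=0$, the claim follows.

By Proposition \ref{prop-exact}, some bundle $E$ of type $\zeta$ is orthogonal to $F\oplus V$. A subbundle of $E|_Y$ of larger slope would produce a nonzero section of $E|_Y\te V$, by Riemann--Roch. Thus $E|_Y$ is semistable. A saturated destabilizing subsheaf of $E$ would restrict to a destabilizing subsheaf of $E|_Y$, so $E$ is semistable too.
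\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-surface}]
The equation for $t$ says that the type $\zeta$ determined by $(D,t)$ has $\theta(\cI_Z)=0$. Every interpolating bundle with $c_1/\rk\equiv D$ therefore has type $\zeta$. The inequality says that $s<0$, so $\cI_Z\in\cA_s$. Now apply Theorem \ref{thm-surface}.
\end{proof}

\begin{remark}\label{rem-Ulrich}
Some lower bound on $t$ is necessary in Theorem \ref{thm-surface}, even if the bundle is not required to be semistable. Take $B=-\frac32H$ and $t=\hf$. The objects $\OO_X(-1)$ and $\OO_X(-2)[1]$ are stable \cite{AB}, and both have phase $\hf$. A bundle orthogonal to their direct sum is, by definition, an Ulrich bundle for $H$. Anghel \cite{An} has constructed smooth surfaces with a very ample divisor for which no Ulrich bundle exists.
\end{remark}

\end{document}
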